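\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\ep}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lp}{(\!(\,}
\newcommand{\rp}{\,)\!)}

\title[Mutual singularity and unlikely intersections]{Mutual singularity of bifurcation measures and unlikely intersections for dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bifurcation measures of two marked points in one-parameter families of rational maps are mutually singular, unless the points are dynamically related or both families are exceptional. The proof is local and uses no arithmetic. In particular, the maximal entropy measures of two non-exceptional rational maps are equal or mutually singular. We deduce that distinct non-exceptional canonical heights are linearly independent, and that the Galois orbits of the preperiodic parameters of two unrelated marked points concentrate on disjoint compact sets.
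\end{abstract}

\maketitle

\section{Introduction}

For $a\in\bC$, let $M_a$ be the set of parameters $t$ for which $a$ has bounded orbit under $z^2+t$. In answer to a question of Zannier, Baker and DeMarco \cite{BD} proved the following.

\begin{thm*}[Baker, DeMarco 2011]
For $a,b\in\bC$ the following are equivalent:
\begin{enumerate}
\item $a$ and $b$ are both preperiodic under $z^2+t$ for infinitely many $t$,
\item $M_a$ and $M_b$ have the same equilibrium measure,
\item $a^2=b^2$.
\end{enumerate}
\end{thm*}

Fili \cite{Fili} showed that the square root of the Arakelov-Zhang pairing is a metric. By estimating the distance between the equilibrium measures of $M_0$ and $M_1$ he made the case $(a,b)=(0,1)$ effective, and Buff \cite{Buff} later determined the parameters in that case. The passage from equal measures to a dynamical relation has since been carried out for families of polynomials by Baker and DeMarco \cite{BD2} and Favre and Gauthier \cite{FG}, and for critical points of rational maps by Ji and Xie \cite{DAO} in their proof of the dynamical Andr\'e-Oort conjecture for curves. For recent work on uniform and higher-dimensional versions, see \cite{DM,GY,JY}.

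In the theorem above and its generalizations, arithmetic equidistribution supplies two measures that agree everywhere. Our main result is that it is enough for them to overlap on a set of positive measure. It holds for arbitrary marked points and for two different families of rational maps.

A \emph{pair} $(f,a)$ over a Riemann surface $\Lambda$ consists of a holomorphic family $(f_t)_{t\in\Lambda}$ of rational maps of degree at least $2$ and a holomorphic map $a:\Lambda\to\bP^1$. It is \emph{algebraic} if $\Lambda$ is a smooth irreducible algebraic curve and $f,a$ are morphisms. We write $\mu_a$ for its bifurcation measure, which is defined in Section \ref{sec:background}. For $z^2+t$ and constant $a$, it is half the equilibrium measure of $M_a$.

A rational map is \emph{exceptional} if it is a Latt\`es map, or is conjugate to $z^{\pm d}$ or to plus or minus a Chebyshev polynomial. A family is \emph{non-exceptional} if at most countably many of its parameters give exceptional maps. Two pairs $(f,a)$ and $(g,b)$ are \emph{dynamically related} if there are $p,q\geq1$ such that, for all $t$ in some nonempty open set, $(a(t),b(t))$ lies on a curve $W_t\subset\bP^1\times\bP^1$ of bounded degree which has no horizontal or vertical component and satisfies $(f_t^p,g_t^q)(W_t)\subset W_t$.

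\begin{thm}\label{thm:main}
Let $(f,a)$ and $(g,b)$ be algebraic pairs over the same complex curve. Suppose that $f$ is non-exceptional and that $\mu_a,\mu_b\neq0$. Then the following are equivalent:
\begin{enumerate}
\item $\mu_a$ and $\mu_b$ are not mutually singular,
\item $\mu_b=c\mu_a$ for a rational number $c>0$,
\item $(f,a)$ and $(g,b)$ are dynamically related.
\end{enumerate}
The implication $(1)\Rightarrow(3)$ holds for pairs over any Riemann surface, algebraic or not.
\end{thm}

Thus the equilibrium measures of $M_0$ and $M_1$ are carried by disjoint Borel sets, as are those of $M_a$ and $M_b$ whenever $a^2\neq b^2$. Constant families give a statement about the maximal entropy measure $\mu_f$ of a single map.

\begin{thm}\label{thm:constant}
Let $f,g\in\bC(z)$ have degree at least $2$, with $f$ non-exceptional, and let $\sigma:U\to\bP^1$ be a nonconstant holomorphic map on a connected open set $U\subset\bP^1$. Then either $\mu_f|_U$ and $\sigma^*\mu_g$ are mutually singular, or the graph of $\sigma$ lies in an algebraic curve that is preperiodic under some $(f^p,g^q)$. In particular, $\mu_f$ and $\mu_g$ are equal or mutually singular.
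\end{thm}

\begin{rmk}
The hypothesis on $f$ is needed, since the maximal entropy measures of all Latt\`es maps are equivalent to area. When $g$ is a Latt\`es map, the last assertion is Zdunik's theorem that $\mu_f$ is singular with respect to area \cite{Zdunik}. Maps with $\mu_f=\mu_g$ were described by Levin and Przytycki \cite{LP}. The closest earlier results we know are those of Dujardin, Favre and Gauthier \cite{DFG} and of Ji and Xie \cite{JX}. They assume that $\sigma$ matches the two Julia sets and compares the two measures throughout an open set. Our proof uses the theorem of Ji and Xie.
\end{rmk}

We give two arithmetic applications. The first says that canonical measures are in general position for Fili's metric: any finite set of them spans a nondegenerate Euclidean simplex. In particular the triangle inequality between three of them is strict. We write $\langle f,g\rangle$ for the Arakelov-Zhang pairing and $\hat h_f$ for the canonical height.

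\begin{thm}\label{thm:gram}
Let $f_0,\dots,f_r$ be non-exceptional rational maps of degree at least $2$ over a number field $K$, with pairwise distinct sets of preperiodic points. Then the matrix
\[
\big(\langle f_i,f_0\rangle+\langle f_j,f_0\rangle-\langle f_i,f_j\rangle\big)_{1\leq i,j\leq r}
\]
is positive definite, and the functions $\hat h_{f_0},\dots,\hat h_{f_r}$ on $\bP^1(\overline K)$ are linearly independent over $\bR$.
\end{thm}

The second concerns Zannier's question. For unrelated marked points, the two sets of preperiodic parameters stay a definite distance apart once a small proportion of each Galois orbit is discarded.

\begin{thm}\label{thm:separation}
Let $(f,a)$ and $(g,b)$ be algebraic pairs over a curve $\Lambda$, defined over a number field $K\subset\bC$. Suppose that $f$ is non-exceptional, that $\mu_a,\mu_b\neq0$, and that the pairs are not dynamically related. For every $\ep>0$ there are $\eta>0$ and disjoint compact sets $X_a,X_b\subset\Lambda(\bC)$ such that, for all but finitely many $t\in\Lambda(\overline K)$:
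\begin{enumerate}
\item if $\hat h_{f_t}(a(t))<\eta$, then a proportion at least $1-\ep$ of the $K$-conjugates of $t$ lie in $X_a$;
\item if $\hat h_{g_t}(b(t))<\eta$, then a proportion at least $1-\ep$ of them lie in $X_b$.
\end{enumerate}
\end{thm}

Taking $\ep<1/2$ gives the finiteness of the set of simultaneously preperiodic parameters predicted in \cite{DeMarco}. That consequence uses only the case of proportional measures in Theorem \ref{thm:main}.

The proof of Theorem \ref{thm:main} rescales the parameter twice. The first rescaling, at a density point, produces a symmetry between two Julia sets, as in \cite{DAO}. On a small disc, iterates of $a$ and $b$ then satisfy the corresponding relation up to a small displacement $\tau(t)$ of the parameter. The new step is to show that $\tau=0$. If it is not, we rescale again at a radius proportional to $\abs{\tau(t)}$. The displacement becomes a translation which preserves the limit measure up to a constant, and this contradicts a theorem of Levin. The difficulty is that the second radius is prescribed, while the measures can be compared only at points of a measurable set. We overcome it with Lemma \ref{lemma:normal}, which allows rescaling on any disc where the measure is doubling, and a covering argument that finds such a disc at the prescribed radius.

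\section{Background and Notation}\label{sec:background}

\subsection{Bifurcation measures}
We write $D(t,r)$ for an open disc and $\bD=D(0,1)$. The sphere carries the metric $\abs{dz}/(1+\abs z^2)$, and $\norm{x'}=\abs{x'}/(1+\abs x^2)$ is the spherical derivative of a meromorphic function $x$. Let $\omega$ be the spherical area form of mass $1$, so that $x^*\omega=\pi^{-1}\norm{x'}^2dA$. In one variable, $dd^c=\frac1{2\pi}\Delta$.

Let $f$ be a family of degree $d$ over a disc, and let $F_t$ be a homogeneous lift depending holomorphically on $t$. The function
\[
\gamma(t,[Z])=\lim_{n\to\infty}d^{-n}\log\norm{F_t^n(Z)}-\log\norm Z
\]
is continuous. The Green current of the family is $T_f=\omega+dd^c\gamma$, and the maximal entropy measure of $f_t$ is $\mu_{f_t}=\omega+dd^c\gamma(t,\cdot)$. The latter is supported exactly on the Julia set $J(f_t)$ and satisfies $f_t^*\mu_{f_t}=d\,\mu_{f_t}$. The \emph{bifurcation measure} of $(f,a)$ is the positive measure
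\[
\mu_a=a^*\omega+dd^c\big(\gamma(t,a(t))\big).
\]
It does not depend on the lift, so it is defined over any Riemann surface. These measures have continuous local potentials, hence no atoms. With $a_n(t)=f_t^n(a(t))$ we have
\begin{equation}\label{eqn:invariance}
d^n\mu_a=\mu_{a_n}=a_n^*\omega+dd^c\big(\gamma(t,a_n(t))\big).
\end{equation}
See \cite{DeMarco} for background.

If $t_k$ and $\phi_k$ are holomorphic maps on a plane domain, and $t_k\to t_0$ (a constant) and $\phi_k\to\phi$ locally uniformly, then continuity of $\gamma$ gives the weak convergence
\begin{equation}\label{eqn:continuity}
\phi_k^*\omega+dd^c\big(\gamma(t_k,\phi_k)\big)\longrightarrow\phi^*\mu_{f_{t_0}}.
\end{equation}
The limit is zero if $\phi$ is constant. Otherwise it is the usual pullback, which has no atoms and has support $\phi^{-1}(J(f_{t_0}))$. We write $\nu\propto\nu'$ if $\nu=c\nu'$ for some constant $c>0$.

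\subsection{Symmetries of Julia sets}
We need two rigidity theorems, in the following special cases.

\begin{thm}[Levin \cite{Levin}; see also \cite{LP}]\label{thm:levin}
Let $f$ be a non-exceptional rational map and $V$ a disc centered at a point of $J(f)$. Let $S_j:V\to\bP^1$ be injective holomorphic maps with $S_j^*\mu_f\propto\mu_f|_V$. If $S_j$ converges uniformly to the identity, then $S_j$ is the identity for all large $j$.
\end{thm}

\begin{thm}[Ji, Xie \cite{JX}]\label{thm:jixie}
Let $f,g$ be rational maps of degree at least $2$, with $f$ non-exceptional. Let $\sigma$ be an injective holomorphic map on a disc $V$ that meets $J(f)$, and suppose that $\sigma^*\mu_g\propto\mu_f|_V$. Then the graph of $\sigma$ lies in an irreducible algebraic curve that is preperiodic under $(f^p,g^q)$ for some $p,q\geq1$.
\end{thm}

\subsection{Invariant curves}
A \emph{relation} for $(f^p,g^q)$ is a nonconstant bihomogeneous form $P$ on $\bP^1\times\bP^1$ which divides $P\circ(f^p,g^q)$ and whose zero set has no horizontal or vertical component. Every component of its zero set is preperiodic. Conversely, if an irreducible curve is preperiodic and is neither horizontal nor vertical, then the reduced equation of the union of its forward images is a relation. If $P$ is a relation, so is $P\circ(f^n,g^m)$ for all $n,m\geq0$.

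\begin{lemma}\label{lemma:curve}
Let $P$ be a relation for $(f^p,g^q)$, and let $\sigma$ be an injective holomorphic map on a disc $V$ with $P(z,\sigma(z))=0$. Then $\sigma^*\mu_g\propto\mu_f|_V$.
\end{lemma}

\begin{proof}
Let $Z$ be the normalization of the component containing the graph, with projections $\pi_1,\pi_2$. We show that $\pi_1^*\mu_f\propto\pi_2^*\mu_g$. This property is preserved by pullback under $(f^p,g^q)$, so we may assume that the component is periodic. An iterate then induces a self-map $h$ of $Z$ of some degree $D\geq2$. The probability measures $\pi_1^*\mu_f/\deg\pi_1$ and $\pi_2^*\mu_g/\deg\pi_2$ both satisfy $h^*\nu=D\nu$. Their difference is $dd^cu$ with $u$ continuous, and $dd^cu=D^{-j}dd^c(u\circ h^j)\to0$.
\end{proof}

\begin{lemma}\label{lemma:persist}
Let $f,g$ be families over a disc $\Lambda$. There is a countable set $\Sigma\subset\Lambda$ such that, for $t_0\notin\Sigma$, every relation for $(f_{t_0}^p,g_{t_0}^q)$ extends to a holomorphic family of relations $P_t$ for $(f_t^p,g_t^q)$, defined for $t$ near $t_0$.
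\end{lemma}

\begin{proof}
Fix $p$, $q$ and a bidegree. The points $(t,[P])$ for which $P$ divides $P\circ(f_t^p,g_t^q)$ form an analytic subset of $\Lambda\times\bP^M$. Partition it into countably many complex manifolds. On each, the holomorphic function $t$ has countably many critical values, because it is constant on every irreducible component of its critical set. Let $\Sigma$ be the set of all these values, over all $p$, $q$ and bidegrees. Through every point above $t_0\notin\Sigma$ there passes a local holomorphic section. Having no horizontal or vertical component is an open condition.
\end{proof}

\subsection{Mutual energy}\label{sec:energy}
A rational map $f$ over a number field has a canonical adelic measure $\rho_f$, whose archimedean components are maximal entropy measures. The mutual energy pairing $\lp\cdot,\cdot\rp$ is positive definite on the real span of the differences of adelic measures, and
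\[
\langle f,g\rangle=\tfrac12\lp\rho_f-\rho_g,\rho_f-\rho_g\rp;
\]
see \cite{FRL,Fili}. By \cite{PST}, if $x_k$ are distinct points with $\hat h_f(x_k)\to0$, then $\hat h_g(x_k)\to\langle f,g\rangle$.

\section{The dichotomy for bifurcation measures}

Until Section \ref{sec:proofs}, $\Lambda\subset\bC$ is a disc and all pairs are defined on a larger disc. The families $f$ and $g$ have degrees $d$ and $e$, and $b_m(t)=g_t^m(b(t))$.

\subsection{Estimates for one marked point}

\begin{lemma}\label{lemma:normal}
There is a constant $A\geq1$ such that, if $D(t,r)\subset\Lambda$ and $d^n\mu_a(D(t,r))\leq1/2$, then $\norm{a_n'(t)}\leq A/r$.
\end{lemma}

\begin{proof}
Otherwise there are such triples $(t_k,r_k,n_k)$ with $r_k\norm{a_{n_k}'(t_k)}\to\infty$, and the maps $a_{n_k}(t_k+r_kw)$ are not normal at $0$. Zalcman's lemma \cite{Zalcman} gives, along a subsequence, points $s_k\in D(t_k,r_k/2)$ and radii $\ep_k=o(r_k)$ such that $a_{n_k}(s_k+\ep_kw)$ converges to a nonconstant meromorphic function $\Phi$ on $\bC$. We may assume that $s_k\to s$. By \eqref{eqn:invariance} and \eqref{eqn:continuity}, $\Phi^*\mu_{f_s}$ has mass at most $1/2$. But $\Phi$ omits at most two values, so this mass is at least $1$.
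\end{proof}

The next lemma is a weak local version of a theorem of De Th\'elin, Gauthier and Vigny \cite{DGV}, who obtain exponential growth in algebraic families. We give a direct proof.

\begin{lemma}\label{lemma:growth}
For $\mu_a$-almost every $t\in\Lambda$ we have $\norm{a_n'(t)}\geq n^5$ for all large $n$.
\end{lemma}

\begin{proof}
Put $v_n=\norm{a_n'}$. The estimates below are on fixed discs slightly larger than $\Lambda$, with constants independent of $n$ and $k$. The chain rule gives
\begin{equation}\label{eqn:chain}
v_{n+k}+1\leq C_1^k(v_n+1).
\end{equation}
Integrating \eqref{eqn:invariance} against a cutoff function gives $\int v_n^2\,dA\leq Cd^n$.

Let $R=n^5$, and for $c\in\{R^2,2R^2\}$ consider the smooth function $\ell_c=\log(v_n^2+c)$. Where $v_n\neq0$ we have $\Delta\log v_n^2=-8v_n^2$, and $\ell_c$ is a convex function of $\log v_n^2$ with slope in $[0,1]$. Hence $\Delta\ell_c\geq-8v_n^2$ everywhere, so $\abs{\Delta\ell_c}\leq\Delta\ell_c+16v_n^2$. Also $0\leq\ell_c\leq Cn$ by \eqref{eqn:chain}. Integration against a cutoff function now gives $\norm{\Delta\ell_c}_{L^1}\leq Cd^n$.

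The function
\[
u=\ell_{2R^2}-\ell_{R^2}=\log\Big(1+\frac{R^2}{v_n^2+R^2}\Big)
\]
satisfies $0\leq u\leq1$ and $u\cdot(v_n+1)^2\leq2R^2$, and $u\geq\log(3/2)$ where $v_n\leq R$. Let $\chi\geq0$ be a cutoff function equal to $1$ on $\Lambda$. The interior estimate for $\norm{\nabla u}_{L^1}$ in terms of $\norm{\Delta u}_{L^1}+\norm u_{L^1}$ gives $\norm{\Delta(\chi u)}_{L^1}\leq Cd^n$. We apply \eqref{eqn:invariance} at time $n+k$ and use \eqref{eqn:chain}:
\begin{align*}
d^{n+k}\int\chi u\,d\mu_a&=\frac1\pi\int\chi u\,v_{n+k}^2\,dA+\int\gamma(t,a_{n+k}(t))\,dd^c(\chi u)\\
&\leq C\big(C_1^{2k}n^{10}+d^n\big).
\end{align*}
With $k=\lceil\sqrt n\,\rceil$ this gives $\mu_a(\Lambda\cap\{v_n\leq n^5\})\leq Cd^{-\sqrt n}$. The Borel-Cantelli lemma finishes the proof.
\end{proof}

We now show that freezing the parameter after a large time has almost no effect on the later iterates. This is a form of the similarity between parameter space and dynamical space discovered by Tan Lei \cite{Tan}; compare \cite{DAO}. No assumption on the critical orbits is needed.

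\begin{lemma}\label{lemma:freeze}
Let $n$ be sufficiently large and $r$ sufficiently small, depending only on $f$. Let $D(t,r)\subset\Lambda$ and $N\geq n$. Suppose that $a_N$ is injective on $D(t,r)$ and that
\[
\norm{a_j'(t)}\geq j^5\quad\text{and}\quad\operatorname{diam}a_j(D(t,r))\leq\tfrac1{10}\qquad\text{for }n\leq j\leq N.
\]
Then there is a holomorphic function $H$ on $D(0,1/2)$ with $\abs{H(w)-w}\leq1/n$ and
\[
f_t^{N-n}\big(a_n(t+rw)\big)=a_N\big(t+rH(w)\big).
\]
\end{lemma}

\begin{proof}
Put $\phi_j(w)=a_j(t+rw)$ and $\theta_j=j^{-2}$. Define $R_N=1$ and $R_{j-1}=R_j-2\theta_j$ for $n<j\leq N$. As $n$ is large, every $R_j$ is at least $3/4$. We prove by descending induction that $\phi_j$ is injective on $D(0,R_j)$.

Suppose this holds for some $j>n$, and rotate the sphere so that $\phi_j(0)=0$. Since $\phi_j(w)=f_{t+rw}(\phi_{j-1}(w))$ and the image of $\phi_j$ is small,
\[
\abs{f_t(\phi_{j-1}(w))-\phi_j(w)}\leq Cr,
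\]
with $C$ depending only on $f$. Let $\abs w<R_j-\theta_j$. Koebe's distortion theorem gives $\abs{\phi_j'(w)}\geq rj^5\theta_j/8$. By the quarter theorem, $\phi_j(D(w,\theta_j/2))$ contains the disc about $\phi_j(w)$ of radius $rj^5\theta_j^2/64=rj/64>Cr$. Hence on $D(0,R_j-\theta_j)$ we can write
\[
f_t\circ\phi_{j-1}=\phi_j\circ h_j,\qquad\abs{h_j(w)-w}\leq\theta_j/2,
\]
with $h_j$ holomorphic. Cauchy's estimate gives $\abs{h_j'-1}\leq1/2$ on $D(0,R_{j-1})$. So $h_j$ is injective there, and therefore so is $\phi_{j-1}$.

Since $\sum_{j>n}\theta_j\leq1/n$, the composition $H=h_N\circ\dots\circ h_{n+1}$ is defined on $D(0,1/2)$ and has the stated properties.
\end{proof}

\subsection{Rescaling two measures}
Suppose that $\mu_a$ and $\mu_b$ are not mutually singular on $\Lambda$. Let $\kappa$ be the density of the absolutely continuous part of $\mu_b$ with respect to $\mu_a$. It is positive on a set of positive $\mu_a$-measure. By the differentiation theorem for Radon measures \cite[Ch.~2]{Mattila}, for $\mu_a$-almost every $t$,
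\[
\abs{\mu_b-\kappa(t)\mu_a}(D(t,r))=o\big(\mu_a(D(t,r))\big)\qquad\text{as }r\to0.
\]
Egorov's theorem and Lemma \ref{lemma:growth} therefore give a compact set $E\subset\Lambda\cap\supp\mu_a\cap\supp\mu_b$ with $\mu_a(E)>0$, and an integer $j_0$, such that:
\begin{enumerate}
\item[(E1)] The restrictions of $\mu_a$ and $\mu_b$ to $D(t,r)$, normalized to have mass $1$, differ in total variation by $o(1)$ as $r\to0$, uniformly for $t\in E$.
\item[(E2)] $\norm{a_j'(t)}\geq j^5$ and $\norm{b_j'(t)}\geq j^5$ for all $t\in E$ and $j\geq j_0$.
\end{enumerate}
We fix $E$, and a constant $A$ for which Lemma \ref{lemma:normal} holds for both pairs.

\begin{lemma}\label{lemma:rescale}
Let $t_k\in E$ converge to $t_0$, let $r_k\to0$, and suppose that for some $c>0$,
\begin{equation}\label{eqn:doubling}
\mu_a\big(E\cap D(t_k,r_k/2)\big)\geq c\,\mu_a\big(D(t_k,r_k)\big).
\end{equation}
Let $n_k$ and $m_k$ be the largest integers with $d^{n_k}\mu_a(D(t_k,r_k))\leq1/2$ and $e^{m_k}\mu_b(D(t_k,r_k))\leq1/2$. Then $n_k,m_k\to\infty$. In the coordinate $w=(t-t_k)/r_k\in\bD$, along a subsequence, $a_{n_k}\to\phi$ and $b_{m_k}\to\psi$ locally uniformly, and $d^{n_k}\mu_a|_E\to\nu$ weakly, where
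\begin{equation}\label{eqn:limit}
\begin{gathered}
\norm{\phi'(w)},\ \norm{\psi'(w)}\leq\frac A{1-\abs w},\qquad \nu\big(\overline{D(0,1/2)}\big)\geq\frac c{2d},\\
\nu\leq\phi^*\mu_{f_{t_0}},\qquad\psi^*\mu_{g_{t_0}}=\lambda\,\phi^*\mu_{f_{t_0}}\quad\text{for some }\lambda\in[1/e,d].
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The integers tend to infinity because the measures have no atoms. Lemma \ref{lemma:normal} gives the derivative bounds for the rescaled maps, and so a convergent subsequence. By \eqref{eqn:invariance} and \eqref{eqn:continuity}, the measures $d^{n_k}\mu_a$ and $e^{m_k}\mu_b$ converge to $\phi^*\mu_{f_{t_0}}$ and $\psi^*\mu_{g_{t_0}}$. Their masses on $D(t_k,r_k)$ lie in $[\frac1{2d},\frac12]$ and $[\frac1{2e},\frac12]$, so (E1) gives the proportionality. The lower bound for $\nu$ follows from \eqref{eqn:doubling}.
\end{proof}

Whenever \eqref{eqn:limit} holds, $\phi$ and $\psi$ are nonconstant and $\nu$ is a nonzero measure without atoms. For fixed $c$ and $t_0$, every sequence of triples $(\phi,\psi,\nu)$ satisfying \eqref{eqn:limit} has a subsequence converging to another such triple.

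\subsection{The local rigidity theorem}

\begin{prop}\label{prop:local}
Suppose that $f$ is non-exceptional and that $\mu_a,\mu_b$ are not mutually singular on $\Lambda$. Then on some disc there are a holomorphic family of relations $P_t$ for some $(f_t^p,g_t^q)$, and integers $n,m\geq0$, such that $P_t(a_n(t),b_m(t))=0$ identically. If $f$ and $g$ are constant families, $P_t$ can be taken independent of $t$.
\end{prop}

\begin{proof}
\emph{Step 1: the first rescaling.}
For $\mu_a$-almost every $t$,
\begin{equation}\label{eqn:eight}
\liminf_{r\to0}\frac{\mu_a(D(t,r))}{\mu_a(D(t,r/2))}\leq8.
\end{equation}
Indeed, where this fails we have $\mu_a(D(t,r))=O(r^3)$, and the set where $\mu_a$ has density zero with respect to area is $\mu_a$-null. Choose a $\mu_a$-density point $t_0\in E$ of $E$ which satisfies \eqref{eqn:eight}, lies outside the set $\Sigma$ of Lemma \ref{lemma:persist}, and has $f_{t_0}$ non-exceptional. Write $\mu=\mu_{f_{t_0}}$ and $\mu'=\mu_{g_{t_0}}$.

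There are radii $r_k\to0$ for which \eqref{eqn:doubling} holds with $t_k=t_0$ and $c=1/10$. Lemma \ref{lemma:rescale} gives integers $n_k,m_k$ and a limit $(\phi_0,\psi_0,\nu_0)$. Choose $w_0\in\supp\nu_0$ that is critical for neither $\phi_0$ nor $\psi_0$. Near $z_0=\phi_0(w_0)\in J(f_{t_0})$, the map $\sigma=\psi_0\circ\phi_0^{-1}$ satisfies $\sigma^*\mu'\propto\mu$. By Theorem \ref{thm:jixie}, its graph lies in the zero set of a reduced relation $P$ for some $(f_{t_0}^p,g_{t_0}^q)$.

The support of $\nu_0$ has no isolated points, so we may move $w_0$ within it to make $(z_0,\sigma(z_0))$ a smooth point of $\{P=0\}$. Extend $P$ to a family $P_t$ by Lemma \ref{lemma:persist}; for constant families take $P_t=P$. The implicit function theorem gives injective maps $\sigma_t$ on a fixed disc about $z_0$, holomorphic in $t$ near $t_0$, with $\sigma_{t_0}=\sigma$ and $P_t(z,\sigma_t(z))=0$. By Lemma \ref{lemma:curve},
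\begin{equation}\label{eqn:sigma}
\sigma_t^*\mu_{g_t}\propto\mu_{f_t}.
\end{equation}

\emph{Step 2: the displacement.}
Fix a small $\beta>0$ and put $B_k=D(t_0+r_kw_0,\beta r_k)$. We write $2B_k$ and $\frac12B_k$ for the concentric discs of twice and half the radius. In the coordinate $w$, both $b_{m_k}$ and $\sigma_u\circ a_{n_k}$ converge to the injective map $\psi_0$ on $D(w_0,4\beta)$, uniformly for $u\in2B_k$. For large $k$ we can therefore write
\begin{equation}\label{eqn:h}
b_{m_k}=\sigma_u\circ a_{n_k}\circ h_{k,u}\qquad\text{on }2B_k,
\end{equation}
where $h_{k,u}(t)$ is holomorphic in $(u,t)\in(2B_k)^2$ and $h_{k,u}(t)-t=o(r_k)$ uniformly. Define
\[
\tau_k(t)=h_{k,t}(t)-t.
\]
By Cauchy's estimate, uniformly for $u,t\in B_k$,
\begin{equation}\label{eqn:tau}
\tau_k(t)=o(r_k),\qquad\tau_k'(t)=o(1),\qquad h_{k,u}'(t)=1+o(1).
\end{equation}
If some $\tau_k$ vanishes identically, then $P_t(a_{n_k}(t),b_{m_k}(t))=0$ on $B_k$ and we are done. We assume that none does and derive a contradiction.

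\emph{Step 3: a doubling disc at the scale of the displacement.}
Fix an integer $L\geq1$ and put $\rho(t)=L\abs{\tau_k(t)}$. For large $k$, \eqref{eqn:tau} shows that $\rho$ is $\frac1{10}$-Lipschitz on $B_k$ and that $D(t,\rho(t))\subset B_k$ for $t\in\frac12B_k$. Let $Y$ be $E\cap\frac12B_k$ with the finitely many zeros of $\tau_k$ removed. Choose a maximal set of points $y_i\in Y$ such that the discs $D(y_i,\rho(y_i)/10)$ are pairwise disjoint.

By maximality and the Lipschitz bound, the discs $D(y_i,\rho(y_i)/2)$ cover $Y$. If $t\in D(y_i,\rho(y_i))$, then $\rho(t)/\rho(y_i)$ lies between $0.9$ and $1.1$. Comparing areas shows that this happens for at most $200$ indices $i$. Hence
\begin{align*}
\sum_i\mu_a\big(E\cap D(y_i,\rho(y_i)/2)\big)&\geq\mu_a\big(E\cap\tfrac12B_k\big),\\
\sum_i\mu_a\big(D(y_i,\rho(y_i))\big)&\leq200\,\mu_a(B_k)\leq100\,d^{-n_k}.
\end{align*}
Put $c_0=\nu_0(D(w_0,\beta/2))>0$. For large $k$ we have $\mu_a(E\cap\frac12B_k)\geq c_0d^{-n_k}/2$. So one of the $y_i$, which we call $s_k$, satisfies
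\[
\mu_a\big(E\cap D(s_k,\rho_k/2)\big)\geq\frac{c_0}{200}\,\mu_a\big(D(s_k,\rho_k)\big),\qquad\rho_k=L\abs{\tau_k(s_k)}.
\]
The constant $c_0/200$ does not depend on $L$.

\emph{Step 4: the second rescaling.}
Apply Lemma \ref{lemma:rescale} to the discs $D(s_k,\rho_k)$. Along a subsequence depending on $L$, we obtain integers $N_k,M_k$ and a limit $(\phi_L,\psi_L,\nu_L)$. Since $D(s_k,\rho_k)\subset D(t_0,r_k)$, we have $N_k\geq n_k$ and $M_k\geq m_k$. By \eqref{eqn:tau} we may also assume that
\begin{equation}\label{eqn:eps}
\tau_k/\rho_k\to\ep_L\quad\text{uniformly on }D(s_k,\rho_k),
\end{equation}
where $\ep_L$ is a constant of modulus $1/L$.

Along a sequence of values $L\to\infty$, the triples $(\phi_L,\psi_L,\nu_L)$ converge to a triple $(\phi,\psi,\nu)$ satisfying \eqref{eqn:limit}. Choose $w_*\in\supp\nu$ with $\abs{w_*}\leq1/2$ that is critical for neither $\phi$ nor $\psi$. Choose $0<\delta\leq1/(80A)$ so that $\phi$ and $\psi$ are injective on $D(w_*,4\delta)$, and choose $w_L\in\supp\nu_L$ with $w_L\to w_*$.

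Now fix $L$ in this sequence so large that $\phi_L$ and $\psi_L$ are injective on $D(w_*,3\delta)$, and that $\abs{w_L-w_*}$ and $1/L$ are less than $\delta/8$. Since $w_L\in\supp\nu_L$, there are points
\[
u_k=s_k+\rho_k(w_L+o(1))\in E.
\]
We check the hypotheses of Lemma \ref{lemma:freeze} on $D(u_k,\delta\rho_k)$, for the times $n_k\leq N_k$ and large $k$. The map $a_{N_k}$ is injective there because it converges to $\phi_L$. The lower bounds on the derivatives are (E2). Lemma \ref{lemma:normal} gives $\norm{a_j'}\leq4A/\rho_k$ on $D(s_k,3\rho_k/4)$ for all $j\leq N_k$, so the images have diameter at most $8A\delta\leq1/10$. The same holds for $b$. We conclude that, uniformly for $\abs w<\delta/2$,
\begin{align}
f_{u_k}^{N_k-n_k}\big(a_{n_k}(u_k+\rho_kw)\big)&\longrightarrow\phi_L(w_L+w),\label{eqn:frozen-a}\\
g_{u_k}^{M_k-m_k}\big(b_{m_k}(u_k+\rho_kw)\big)&\longrightarrow\psi_L(w_L+w).\label{eqn:frozen-b}
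\end{align}

\emph{Step 5: a small translation.}
On $D(0,\delta/4)$ define
\begin{align*}
\Phi_k(w)&=f_{u_k}^{N_k-n_k}\circ a_{n_k}\circ h_{k,u_k}(u_k+\rho_kw),\\
\Psi_k(w)&=g_{u_k}^{M_k-m_k}\circ b_{m_k}(u_k+\rho_kw).
\end{align*}
By \eqref{eqn:sigma}, \eqref{eqn:h} and the invariance of the maximal entropy measures,
\begin{equation}\label{eqn:exact}
\Psi_k^*\mu_{g_{u_k}}\propto\Phi_k^*\mu_{f_{u_k}}.
\end{equation}
By \eqref{eqn:tau} and \eqref{eqn:eps},
\[
h_{k,u_k}(u_k+\rho_kw)=u_k+\tau_k(u_k)+\rho_k(w+o(1))=u_k+\rho_k(w+\ep_L+o(1)).
\]
So \eqref{eqn:frozen-a} and \eqref{eqn:frozen-b} give $\Phi_k(w)\to\phi_L(w_L+w+\ep_L)$ and $\Psi_k(w)\to\psi_L(w_L+w)$.

By \eqref{eqn:continuity}, both sides of \eqref{eqn:exact} converge. The limits are nonzero, since their supports contain $0$ and $-\ep_L$ respectively. They are therefore proportional. As $\psi_L^*\mu'\propto\phi_L^*\mu$, we obtain
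\[
\big(\phi_L(\,\cdot+\ep_L)\big)^*\mu\ \propto\ \phi_L^*\mu\qquad\text{on }D(w_L,\delta/4).
\]
For large $L$, the injective maps
\[
S_L(z)=\phi_L\big(\phi_L^{-1}(z)+\ep_L\big)
\]
are thus defined on a fixed disc centered at $\phi(w_*)\in J(f_{t_0})$ and satisfy $S_L^*\mu\propto\mu$ there. They converge uniformly to the identity as $L\to\infty$. None is the identity, because $\ep_L\neq0$. This contradicts Theorem \ref{thm:levin}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:constant}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (2) implies (1). If (1) holds over a Riemann surface, then it holds on a small coordinate disc, and Proposition \ref{prop:local} applies. The relations $P_t\circ(f_t^n,g_t^m)$ vanish at $(a(t),b(t))$, which gives (3).

Suppose that the pairs are algebraic and that (3) holds. For each bidegree, consider the points $(t,[P])$ such that $P$ is a relation for $(f_t^p,g_t^q)$ vanishing at $(a(t),b(t))$. They form a constructible set, which dominates $\Lambda$ for some bidegree. So there is such a relation over an algebraic closure of $\bC(\Lambda)$. After we replace $(p,q)$ by a multiple, some $(a_n,b_m)$ lies on an irreducible curve that is invariant under $(f^p,g^q)$ and is neither horizontal nor vertical.

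The normalization $Z$ of this curve has a self-map $h$ of degree $D=d^p=e^q$, with $\pi_1\circ h=f^p\circ\pi_1$ and $\pi_2\circ h=g^q\circ\pi_2$. Its genus is at most $1$, and genus $1$ would make $f$ a family of Latt\`es maps. So $Z\cong\bP^1$. Pass to a finite cover of a Zariski open subset of $\Lambda$ over which $h,\pi_1,\pi_2$ are families of rational maps and $(a_n,b_m)$ lifts to a marked point $x$ of $h$.

Over a disc, $\pi_1^*T_f-(\deg\pi_1)T_h=dd^cu$ with $u$ continuous, and pullback by $h$ multiplies this current by $D$. It therefore vanishes, as in Lemma \ref{lemma:curve}. Hence $d^n\mu_a=(\deg\pi_1)\mu_x$, and likewise $e^m\mu_b=(\deg\pi_2)\mu_x$. This proves (2) away from finitely many parameters, and so everywhere, as the measures have no atoms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constant}]
Take the constant families $f,g$ over $U$, with $a(t)=t$ and $b(t)=\sigma(t)$. Then $\mu_a=\mu_f|_U$ and $\mu_b=\sigma^*\mu_g$. If these are not mutually singular, Proposition \ref{prop:local} gives a relation $P\circ(f^n,g^m)$ that vanishes on an open part of the graph of $\sigma$. By analytic continuation the whole graph lies in one component of its zero set, and that component is preperiodic. When $\sigma$ is the identity of $\bP^1$, the diagonal is preperiodic, and the proof of Lemma \ref{lemma:curve} gives $\mu_f=\mu_g$.
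\end{proof}

\section{Applications to heights and unlikely intersections}

\subsection{Proof of Theorem \ref{thm:gram}}
Fix an embedding $K\subset\bC$. Suppose that $\mu_{f_i}$ and $\mu_{f_j}$ are not mutually singular. By Theorem \ref{thm:constant}, the forward images of the diagonal under some $(f_i^p,f_j^q)$ lie in a curve with no horizontal or vertical component. The orbit of a point under $f_i$ is then finite exactly when its orbit under $f_j$ is finite, so $i=j$. Thus $\mu_{f_0},\dots,\mu_{f_r}$ are pairwise mutually singular, and the adelic measures $\rho_i=\rho_{f_i}$ are linearly independent.

The matrix in the theorem has entries $\lp\rho_i-\rho_0,\rho_j-\rho_0\rp$. It is the Gram matrix of independent vectors for a positive definite form, so it is positive definite.

Now suppose that $\sum_ic_i\hat h_{f_i}=0$. Each $\hat h_{f_i}$ differs from the Weil height by a bounded function, so $\sum_ic_i=0$. Evaluating along distinct preperiodic points of $f_j$ gives $\sum_ic_i\langle f_i,f_j\rangle=0$ for each $j$, by Section \ref{sec:energy}. With $\rho=\sum_ic_i\rho_i$ we get
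\[
\lp\rho,\rho\rp=-\sum_{i,j}c_ic_j\langle f_i,f_j\rangle=0.
\]
Hence $\rho=0$, and every $c_i$ vanishes.\qed

\subsection{Proof of Theorem \ref{thm:separation}}
We use the equidistribution theorem of Yuan and Zhang \cite{YZ} (see also \cite{Gauthier}) in the following form. For an algebraic pair over $K$ with $\mu_a\neq0$, the measure $\mu_a$ has finite mass. If $t_k$ are distinct parameters with $\hat h_{f_{t_k}}(a(t_k))\to0$, then their Galois orbits equidistribute to the probability measure $\bar\mu_a$ proportional to $\mu_a$.

By Theorem \ref{thm:main}, $\bar\mu_a$ and $\bar\mu_b$ are mutually singular. So there are disjoint compact sets $Y_a,Y_b$ with $\bar\mu_a(Y_a)>1-\ep$ and $\bar\mu_b(Y_b)>1-\ep$. Let $X_a$ and $X_b$ be disjoint compact neighborhoods of them.

Suppose that for every $\eta>0$, assertion (1) failed for infinitely many $t$. We could then choose distinct $t_k$ with $\hat h_{f_{t_k}}(a(t_k))\to0$, each having a proportion less than $1-\ep$ of its conjugates in $X_a$. Equidistribution would give the interior of $X_a$ measure at most $1-\ep$ for $\bar\mu_a$, contrary to the choice of $Y_a$. The same argument proves (2), and we take the smaller of the two values of $\eta$.\qed

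\end{document}
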